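# Solid ergodicity through the Föllmer drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chifan and Ioana proved that every subequivalence relation of a Bernoulli shift splits into a hyperfinite part and countably many strongly ergodic parts. We strengthen this in three ways, for every countable group. First, the theorem holds for all nonsingular Bernoulli shifts. Second, in the measure-preserving case, a sharp entropy inequality bounds the size and number of the uniformly nonamenable components. It also shows that sparse factor-of-iid percolations are almost hyperfinite on every Cayley graph. Third, for finite-range operators with measurable coefficients, the essential spectrum on the Bernoulli space equals the spectrum along the orbits.

## 1. Introduction

Throughout, Γ is a countable group and λ is its left regular representation. Measure spaces are standard and null sets are ignored.

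A nonsingular action Γ ↷ (X,μ) is *solidly ergodic* if every subequivalence relation $\mathcal R$ of its orbit relation admits a countable $\mathcal R$-invariant partition $X=X_0\sqcup X_1\sqcup\cdots$ such that $\mathcal R|X_0$ is hyperfinite and $\mathcal R|X_i$ is strongly ergodic for $i\ge1$. Chifan and Ioana [CI] proved that $\Gamma\curvearrowright[0,1]^\Gamma$ is solidly ergodic. For exact groups this also follows from Ozawa's work [O].

### Best previous results

- **Other measure-preserving actions.** Boutonnet [B] treated Gaussian actions of representations with a tensor power weakly contained in λ, under a mixing hypothesis. Ding, Kunnawalkam Elayavalli and Peterson [DKP] removed that hypothesis.

- **Nonsingular Bernoulli shifts.** Hasegawa, Isono and Kanda [HIK] proved solid ergodicity of $\Gamma\curvearrowright\prod_h(B,\mu_h)$ under three assumptions: Γ is exact, $B$ has two points, and for each $g$ one has $\mu_{gh}=\mu_h$ for all but finitely many $h$.

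- **Quantitative versions.** Csóka, Mester and Pete [CMP] introduced the property "sparse implies thin" (SiT). It says that a factor-of-iid percolation with η-non-hyperfinite clusters has density bounded below in terms of η and the Cayley graph. They showed that (SiT) is equivalent to their quantitative forms (qI) and (qSI) of the Chifan–Ioana theorem, and proved it for free groups. Frączyk [Fr] proved it for exact groups. The non-exact case was left open; see also the discussion in [PR].

- **Spectra.** For constant-coefficient Markov operators, the spectrum on the mean-zero functions of the Bernoulli shift is the spectrum on $\ell^2\Gamma$ [LN]. See [JT] for a relative version over unimodular random graphs.

### New results

The first theorem removes all three assumptions of [HIK], and extends the solid ergodicity theorem of [DKP] to the nonsingular setting.

**Theorem A.** *The following actions are solidly ergodic.*

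1. *Every nonsingular Bernoulli action $\Gamma\curvearrowright\prod_{i\in I}(B,\mu_i)$, where $B$ is any standard Borel space and Γ acts on the countable set $I$ with amenable stabilizers.*
2. *The nonsingular Gaussian action [AIM] of any affine isometric action on a separable real Hilbert space whose linear part has a tensor power weakly contained in λ.*

*In particular, such an action is strongly ergodic whenever its orbit relation is ergodic and not hyperfinite.*

In the remaining statements, (X,μ) is $[0,1]^\Gamma$ with product Lebesgue measure and action $(gx)_h=x_{g^{-1}h}$.

A *kernel* is a measurable map $x\mapsto p_x\in\mathrm{Prob}(\Gamma)$. It defines a Markov chain that moves from $x$ to $gx$ with probability $p_x(g)$. Given a stationary probability measure ν, sample $x\sim\nu$ and then $\gamma\sim p_x$, and put
$$\rho(p,\nu)=\sup\big\{\mathbb E\langle\lambda(\gamma)\varphi(x),\varphi(\gamma x)\rangle:\ \varphi\in L^2(\nu;\ell^2_{\mathbb R}\Gamma),\ \|\varphi\|=1\big\}\in[0,1].$$
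Write $D(\cdot\|\cdot)$ for relative entropy and $\mathrm I(x;\gamma)$ for mutual information.

**Theorem B.** *If $D(\nu\|\mu)<\infty$ and $\rho=\rho(p,\nu)<1$, then*
$$D(\nu\|\mu)\le\frac{1+\rho}{1-\rho}\;\mathrm I(x;\gamma).$$
*The constant is optimal: for every nonamenable Γ and every $r\in(0,1)$ there are examples with $\rho\to r$ and $D(\nu\|\mu)/\mathrm I(x;\gamma)\to(1+r)/(1-r)$.*

Let $T=\sum_g a_g[g]$ be a finite sum in the algebraic crossed product of $L^\infty(X)$ by Γ, and put $|T|_1=\sum_g\|a_g\|_\infty$. It acts on $L^2(X)$ and on $L^2(X;\ell^2\Gamma)$ by
$$(\kappa(T)f)(x)=\sum_g a_g(x)f(g^{-1}x),\qquad(\Lambda(T)\varphi)(x)=\sum_g a_g(x)\lambda(g)\varphi(g^{-1}x).$$
The substitution $\varphi_z(h)=\varphi(hz)(h)$ identifies Λ(T) with the direct integral, over $z\in X$, of the operators that the first formula defines on $\ell^2(\Gamma z)$.

**Theorem C.** *Let $T$ be as above.*

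1. *If $0<\mu(A)<1$, then $\displaystyle\|\kappa(T)1_A\|\le\|\Lambda(T)\|+\frac{40\,|T|_1}{\log(1/\mu(A))}$.*
2. *The essential norm of κ(T) equals $\|\Lambda(T)\|$, and the essential spectrum of κ(T) equals the spectrum of Λ(T).*

Call a kernel *symmetric* if $p_x(g)=p_{gx}(g^{-1})$. It then generates a subequivalence relation $\mathcal R_p$. Let $\rho_p(x)$ be the spectral radius of the walk on the class of $x$, that is, the $\ell^2$-norm of its transition matrix.

**Corollary D.** *Let $p$ be a symmetric kernel supported in a finite set $F\subset\Gamma$, and let $0<r<1$. Then $Y_r=\{\rho_p\le r\}$ is a union of at most*
$$N=|F|^{(1+r)/(1-r)}$$
*ergodic components of $\mathcal R_p$, each of measure at least $1/N$. Outside $[-r,r]$, the spectrum of the Markov operator on $L^2(Y_r)$ consists of isolated eigenvalues of finite multiplicity. In particular, each of these components has a spectral gap.*

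On $Y_r$, then, "countably many" becomes an explicit finite bound, and "strongly ergodic" becomes "spectral gap".

**Corollary E.** *Let $S\subset\Gamma\setminus\{e\}$ be symmetric with $|S|=d<\infty$, and let $0<\varepsilon<1$. If $\mu(A)<(d+1)^{-4/\varepsilon^2}$, then there is a subequivalence relation $\mathcal E$ on $A$ with finite classes such that*
$$\sum_{s\in S}\mu\{x\in A:\ sx\in A,\ (x,sx)\notin\mathcal E\}\le2\varepsilon d\,\mu(A).$$
*Hence (SiT), and by [CMP] also (qI) and (qSI), hold on every Cayley graph.*

For exact groups, [Fr] also bounds the sizes of the finite classes uniformly. As noted there, such a bound can fail for non-exact groups.

### Method

We reveal the coordinates gradually, using Brownian motions. Conditioning on a set $A$ gives these motions a drift, the Föllmer drift [Fö], whose squared norm is about $2\log(1/\mu(A))$. Where two sets overlap, their drifts differ on average by a bounded amount. For small $A$, the direction of the drift is therefore an almost equivariant vector field on $A$.

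The idea of locating a small set by the coordinates that carry its information also underlies Frączyk's entropy support maps [Fr]. Entropy inequalities for the full Cayley graph appear in [CHV].

## 2. Brownian models and the drift

Let π be an orthogonal representation of Γ on $\ell^2_{\mathbb R}(I)$, with $I$ countable. A *Brownian model of type π* for a nonsingular action Γ ↷ (X,μ) is a nonsingular action Γ ↷ (Ω,P) with the following structure.

- **(M1)** There is an equivariant measure-preserving map Ω → X such that $\mathbb E[f\circ g\mid X]=\mathbb E[f\mid X]\circ g$ for all bounded $f$ and all $g$.

- **(M2)** There are a Γ-invariant filtration $(\mathcal F_t)_{0\le t\le1}$ satisfying the usual conditions, and independent $(\mathcal F_t)$-Brownian motions $W=(W^i)_{i\in I}$. Every $f\in L^2(P)$ has the form $\mathbb Ef+\int_0^1\langle v_t,dW_t\rangle$, with $v$ predictable and $\mathbb E\int_0^1|v_t|^2dt<\infty$.

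- **(M3)** Writing $W(h)=\sum_i h_iW^i$, the process $W(\pi(g)\delta_i)\circ g-W^i$ has finite variation for all $g$ and $i$.

**Lemma 1.** *A nonsingular Bernoulli action over $I$ has a Brownian model whose type is the permutation representation on $\ell^2(I)$. A nonsingular Gaussian action has one whose type is its linear part. For $[0,1]^\Gamma$ one can take Ω = X and π = λ.*

*Proof.* Consider the Bernoulli case, and let $(C,w)$ be Wiener space on the time interval [0,1]. Nonsingularity implies that the measures $\mu_i$ along each orbit $O\subset I$ are equivalent. Choose one of them, $\mu_O$, and a Borel map $C\to B$ sending $w$ to $\mu_O$. Disintegrate $w=\int w^O_y\,d\mu_O(y)$ over this map.

For $i\in O$, the measure $P_i=\int w^O_y\,d\mu_i(y)$ is equivalent to $w$. Put $(\Omega,P)=\prod_i(C,P_i)$, with the shift action. Then
$$P=\int P_x\,d\mu(x),\qquad P_x=\bigotimes_i w^{\Gamma i}_{x_i},\qquad g_*P_x=P_{gx}.$$
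This gives nonsingularity and (M1).

Take the usual augmentation of the filtration generated by the coordinate paths. By Girsanov's theorem, the $i$-th path differs by a process of finite variation from a $P_i$-Brownian motion $W^i$. This gives (M3).

The martingale representation property survives an equivalent change of measure [JaS, §III.5]. So every bounded function of the $i$-th path is a constant plus a stochastic integral against $W^i$. By Itô's product rule, a product of finitely many such functions, for distinct $i$, has the form required in (M2). These products span a dense subspace of $L^2(P)$, so (M2) follows from the Itô isometry.

Now let α be an affine isometric action on $H=\ell^2_{\mathbb R}(I)$. Let Ω be the Gaussian space of $L^2([0,1];H)$, on which α acts pointwise. Splitting off the constant functions identifies Ω with $X\times X'$, where the action is diagonal and preserves the measure of $X'$. This gives (M1). Let $W_t(h)$ be the Gaussian variable indexed by $1_{[0,t]}h$, and use its augmented filtration. Then (M2) is Itô's representation theorem, and the difference in (M3) is linear in $t$.

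Finally, $([0,1],\mathrm{Leb})\cong(C,w)$, which gives the last assertion. ∎

Fix a Brownian model. Put $\mathcal K=L^2([0,1];\ell^2_{\mathbb R}(I))$, with norm $\|\cdot\|$ and with π acting pointwise.

Let $\nu=fP$ be a probability measure and put $M_t=\mathbb E[f\mid\mathcal F_t]$. By (M2) and the usual approximation and localization, $M$ is continuous and $M=1+\int\langle v,dW\rangle$ with $\int_0^1|v|^2<\infty$ almost surely. The *drift* of ν is
$$u^\nu_t=1_{\{M_t>0\}}\,v_t/M_t.$$
In particular $u^P=0$. On $\{f>0\}$ the path of $M$ stays positive. There $u^\nu\in\mathcal K$, and Itô's formula gives
$$\log M_t=\int_0^t\langle u^\nu,dW\rangle-\frac12\int_0^t|u^\nu|^2ds.\tag{1}$$
By Girsanov's theorem for absolutely continuous measures, $W^\nu=W-\int u^\nu ds$ is a family of independent Brownian motions under ν.

Parts (a)–(c) of the next lemma are classical; see [Fö] and the theory of Hellinger processes in [JaS, Ch. IV]. We include the proofs. Write $g^*\nu$ for the measure $A\mapsto\nu(gA)$.

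**Lemma 2.** *Let $\nu=fP$ and $\nu'=f'P$ be probability measures.*

*(a) For every measurable $A$ and every $R>0$, we have $\nu(A\cap\{\|u^\nu\|^2\le R\})\le e^{R/2}P(A)^{1/2}$.*

*(b) $\int\sqrt{ff'}\,\|u^\nu-u^{\nu'}\|^2\,dP\le8$.*

*(c) If $\nu\ll\nu'$, then $\int\|u^\nu-u^{\nu'}\|^2\,d\nu=2D(\nu\|\nu')$.*

*(d) $u^{g^*\nu}=\pi(g)^{-1}(u^\nu\circ g)+u^{g^*P}$ holds $g^*\nu$-almost everywhere.*

*Proof.* Write $u,u'$ for the drifts and $M,M'$ for the density martingales.

(a), (b). Let $\tau_n$ be the first time that $\min(M,M')\le1/n$, or 1 if there is no such time. Put $\operatorname{Exp}(v)=\exp(\int\langle v,dW\rangle-\frac12\int|v|^2)$. Up to time $\tau_n$, formula (1) and the parallelogram law give
$$M^2e^{-\int|u|^2}=\operatorname{Exp}(2u),\qquad\sqrt{MM'}\,e^{\frac18\int|u-u'|^2}=\operatorname{Exp}\Big(\frac{u+u'}2\Big).$$
The stopped exponentials are nonnegative local martingales, so their expectations are at most 1. On $\{ff'>0\}$ we have $\tau_n=1$ eventually. Fatou's lemma, with $\nu'=\nu$ for the first inequality, gives
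$$\int_{\{f>0\}} f^2e^{-\|u\|^2}dP\le1,\qquad\int_{\{ff'>0\}}\sqrt{ff'}\,e^{\|u-u'\|^2/8}dP\le1.$$
The first inequality and Cauchy–Schwarz give (a). The second gives (b).

(c) Put $z=u-u'$. By (1), ν-almost surely,
$$\log(M_t/M'_t)=\int_0^t\langle z,dW^\nu\rangle+\frac12\int_0^t|z|^2ds.$$
Stop at the first time $\sigma_n$ when $\int|z|^2$ reaches $n$, or at time 1, and take ν-expectations. This shows that $\frac12\mathbb E_\nu\int_0^{\sigma_n}|z|^2$ is the relative entropy of the restrictions of ν and $\nu'$ to $\mathcal F_{\sigma_n}$. Hence $\frac12\mathbb E_\nu\|z\|^2\le D(\nu\|\nu')$. If the left side is infinite, we have equality. If it is finite, we can take expectations at $t=1$ without stopping, which again gives equality.

(d) Under $g^*\nu$, both $W^\nu(\pi(g)\delta_i)\circ g$ and $W^{g^*\nu}(\delta_i)$ are continuous martingales starting at 0. By (M3) their difference has finite variation, so they coincide. That is, $g^*\nu$-almost surely,
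$$W^i-W(\pi(g)\delta_i)\circ g=\int\big\langle u^{g^*\nu}-\pi(g)^{-1}(u^\nu\circ g),\,\delta_i\big\rangle\,ds.$$
The left side does not depend on ν. Comparing with the case $\nu=P$ proves (d). ∎

When Γ preserves $P$, part (d) says that
$$u^{g_*\nu}(g\omega)=\pi(g)u^\nu(\omega)\quad\text{for }\nu\text{-almost every }\omega.\tag{2}$$
We also use an elementary consequence of the triangle inequality. If $a=\|a\|\hat a\neq0$ and $b=\|b\|\hat b$, where $\hat a,\hat b$ are unit vectors in a normed space, then
$$\|\hat a-\hat b\|\le2\|a-b\|/\|a\|.\tag{3}$$

## 3. Proof of Theorem A

A permutation representation with amenable stabilizers is weakly contained in λ. By Lemma 1, it therefore suffices to consider an action with a Brownian model of type π, where $\pi^{\otimes k}$ is weakly contained in λ for some $k\ge1$.

Let $\mathcal R$ be a subequivalence relation of its orbit relation. For an $\mathcal R$-invariant set $Y$, put $Y_g=\{x\in Y:(x,gx)\in\mathcal R\}$.

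**Proposition 3.** *Suppose $Y$ has finite partitions $\alpha_n$ such that $\delta_n=\max_{A\in\alpha_n}\mu(A)\to0$ and*
$$\mu\{x\in Y_g:\alpha_n(gx)\ne\alpha_n(x)\}\to0\quad\text{for every }g\in\Gamma.$$
*Then $\mathcal R|Y$ is hyperfinite.*

*Proof.* We identify subsets of $X$ with their preimages in Ω.

*Step 1: almost equivariant unit vectors.* For $A\in\alpha_n$ let $P_A=P(\cdot\mid A)$, and define $\xi_n=u^{P_A}$ on $A$. Lemma 2(a), multiplied by $P(A)$ and summed over $A$, gives
$$P(Y\cap\{\|\xi_n\|^2\le R\})\le e^{R/2}\delta_n^{1/2}.$$
So $\|\xi_n\|\to\infty$ in measure on $Y$.

Fix $g$, and put $J_g=d(g^*P)/dP$ and $b_g=u^{g^*P}$. The measure $g^*P_A$ has density $1_{g^{-1}A}J_g/P(A)$. By Lemma 2(d), its drift on $g^{-1}A$ is $\pi(g)^{-1}(\xi_n\circ g)+b_g$. Apply Lemma 2(b) to $P_A$ and $g^*P_A$, multiply by $P(A)$, and sum:
$$\sum_{A\in\alpha_n}\int_{A\cap g^{-1}A}J_g^{1/2}\,\big\|\xi_n-\pi(g)^{-1}(\xi_n\circ g)-b_g\big\|^2dP\le8.$$
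The functions $J_g>0$ and $\|b_g\|<\infty$ do not depend on $n$. The domains of integration cover $Y_g$ up to a set of measure $o(1)$. Hence the sequence $\|\pi(g)\xi_n-\xi_n\circ g\|$ is bounded in probability on $Y_g$.

Let $\zeta_n=\xi_n/\|\xi_n\|$, using a fixed unit vector where $\xi_n=0$. By (3),
$$\|\pi(g)\zeta_n-\zeta_n\circ g\|\to0\quad\text{in measure on }Y_g,\text{ for every }g.\tag{4}$$

*Step 2: passage to the regular representation.* The fields $\zeta_n^{\otimes k}$ satisfy (4) for the representation σ on $\mathcal K^{\otimes k}$, which is weakly contained in λ. By approximation in measure and nonsingularity, we may replace them by unit vector fields that take finitely many values and still satisfy (4).

We use weak containment in its standard matrix form. Given unit vectors $v_1,\dots,v_m$, a finite set $F\subset\Gamma$ and $\varepsilon>0$, there are unit vectors $v'_1,\dots,v'_m\in\ell^2(\Gamma\times\mathbb N)$ with
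$$|\langle\lambda(g)v'_a,v'_b\rangle-\langle\sigma(g)v_a,v_b\rangle|<\varepsilon\qquad(g\in F,\ 1\le a,b\le m).$$
Make this substitution in the values of the $n$-th field, with $F\uparrow\Gamma$ and $\varepsilon\to0$ as $n\to\infty$. We obtain unit vector fields $\eta_n$ with values in $\ell^2(\Gamma\times\mathbb N)$ that satisfy (4) for λ.

Define $m_n:Y\to\mathrm{Prob}(\Gamma)$ by
$$m_n(x)(h)=\mathbb E\Big[\sum_j|\eta_n(h,j)|^2\;\Big|\;X\Big](x).$$
For unit vectors, $\big\||v|^2-|v'|^2\big\|_1\le2\|v-v'\|_2$. Together with (M1) and bounded convergence, this gives
$$\int_{Y_g}\|g\cdot m_n(x)-m_n(gx)\|_1\,d\mu(x)\to0.$$
Along a subsequence, the integrands tend to 0 almost everywhere, for all $g$.

*Step 3: Reiter's condition.* Enumerate $\Gamma=\{g_1,g_2,\dots\}$. Let $\theta_x(h)$ be the first point of the sequence $g_1h^{-1}x,\ g_2h^{-1}x,\dots$ that lies in $[x]_{\mathcal R}$. For $x\in Y_g$ we have $\theta_{gx}(gh)=\theta_x(h)$. So the probability measures $\beta^n_x=(\theta_x)_*m_n(x)$ on $[x]_{\mathcal R}$ satisfy
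$$\|\beta^n_x-\beta^n_{gx}\|_1\le\|g\cdot m_n(x)-m_n(gx)\|_1\to0.$$
Thus $\mathcal R|Y$ is amenable. It is hyperfinite by the Connes–Feldman–Weiss theorem, which holds for nonsingular relations ([CFW]; [KM, §10]). ∎

*Proof of Theorem A.* Split $X$ into the diffuse part and the countably many atoms of the measure algebra of $\mathcal R$-invariant sets. The diffuse part has finite invariant partitions into arbitrarily small sets. By Proposition 3, $\mathcal R$ is hyperfinite there.

It remains to show that if $Y$ is an atom and $\mathcal R|Y$ is not strongly ergodic, then $\mathcal R|Y$ is hyperfinite. We use an argument of Jones and Schmidt [JoS]. Put $\mu_Y=\mu(\cdot\mid Y)$. There are sets $A_n\subset Y$ with $\mu_Y(A_n)\to c\in(0,1)$ and $\mu(\phi A_n\triangle A_n)\to0$ for all φ in the full group of $\mathcal R|Y$. Since $g|Y_g$ agrees piecewise with elements of the full group,
$$e_n(g):=\mu\{x\in Y_g:1_{A_n}(gx)\ne1_{A_n}(x)\}\to0.$$
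Every weak-* limit point of $1_{A_n}$ is invariant, so $1_{A_n}\to c$ weak-* on $Y$.

Fix $b$ with $\max(c,1-c)<b<1$. Given $m$, choose $n_1<\dots<n_m$ successively, so large that:

- $e_{n_j}(g_i)\le m^{-2}$ for all $i,j\le m$;
- each atom of the partition generated by $A_{n_1},\dots,A_{n_j}$ has $\mu_Y$-measure at most $b^j$.

The second condition can be met because of the weak-* convergence. The partitions generated by $A_{n_1},\dots,A_{n_m}$ satisfy the hypothesis of Proposition 3 as $m\to\infty$. So $\mathcal R|Y$ is hyperfinite.

Let $X_0$ be the union of the diffuse part and the hyperfinite atoms. The remaining atoms are strongly ergodic. ∎

From now on $X=\Omega=[0,1]^\Gamma$, $P=\mu$ and $\pi=\lambda$. The representation on $\mathcal K$ is then a multiple of λ.

## 4. Proof of Theorem B

Write $D=D(\nu\|\mu)$ and $\iota=\mathrm I(x;\gamma)$. We may assume $D>0$ and $\iota<\infty$.

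Let $q_g=\mathbb P(\gamma=g)$. For $q_g>0$, let $\nu_g$ be the law of $x$ given $\gamma=g$. Stationarity gives
$$\nu=\sum_gq_g\nu_g=\sum_gq_g\,g_*\nu_g.$$
Since μ is invariant, $D(g_*\nu_g\|\mu)=D(\nu_g\|\mu)$. The chain rule for relative entropy, applied to both decompositions, gives
$$\sum_gq_gD(\nu_g\|\mu)=D+\iota,\qquad\sum_gq_gD(\nu_g\|\nu)=\sum_gq_gD(g_*\nu_g\|\nu)=\iota.$$

Consider three random vectors in $\mathcal K$:
$$a=u^\nu(x),\qquad b=\lambda(\gamma)^{-1}u^\nu(\gamma x),\qquad c=u^{\nu_\gamma}(x)=\lambda(\gamma)^{-1}u^{\gamma_*\nu_\gamma}(\gamma x).$$
The last equality is (2). By Lemma 2(c),
$$\mathbb E\|a\|^2=\mathbb E\|b\|^2=2D,\qquad\mathbb E\|c\|^2=2(D+\iota),\qquad\mathbb E\|c-a\|^2=\mathbb E\|c-b\|^2=2\iota.$$
It follows that $\mathbb E\langle a,c\rangle=\mathbb E\langle b,c\rangle=2D$.

The definition of ρ, applied in each copy of $\ell^2_{\mathbb R}\Gamma$ in $\mathcal K$, gives $\mathbb E\langle a,b\rangle\le2\rho D$. By Cauchy–Schwarz,
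$$(4D)^2=\big(\mathbb E\langle a+b,c\rangle\big)^2\le4D(1+\rho)\cdot2(D+\iota).$$
Thus $2D\le(1+\rho)(D+\iota)$, which is the claimed inequality.

*Optimality.* Let Γ be nonamenable and $0<r<1$. There is a finitely supported symmetric probability $q$ on Γ with $\|\lambda(q)\|=r$: take a high convolution power of one with norm less than 1, and mix it with $\delta_e$.

Put $Qf=\sum_gq(g)\,f\circ g$. Choose $f=\sum_hv(h)\operatorname{sign}(x_h-\frac12)$, with $v$ a finitely supported real unit vector, so that $s=\langle Qf,f\rangle$ is close to $r$. For small $t>0$, give $(x,\gamma)$ the law
$$q(g)\big(1+tf(x)+tf(gx)\big)\,d\mu(x).$$
Both $x$ and $\gamma x$ then have law $\nu=(1+t(f+Qf))\mu$. The densities tend to 1 uniformly as $t\to0$, so $\rho\to r$. Taylor expansion gives
$$D=\tfrac{t^2}2\|f+Qf\|^2+O(t^3)\ge\tfrac{t^2}2(1+s)^2+O(t^3),\qquad D+\iota=t^2(1+s)+O(t^3).$$
So $\limsup_{t\to0}\iota/D\le(1-s)/(1+s)$. Letting $s\to r$, and using the inequality already proved for the opposite bound, completes the proof. ∎

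## 5. Proof of Theorem C

We also write Λ(T) for the operator obtained by replacing $\ell^2\Gamma$ with a multiple of it. This does not change the norm.

### Part 1

Put $L=\log(1/\mu(A))$. By taking adjoints, it suffices to bound $|\langle\kappa(T)f,f'\rangle|$ for unit vectors $f,f'$ with $f'$ supported in $A$.

Let $\nu=|f|^2\mu$ and $\nu'=|f'|^2\mu$. Let $\zeta,\zeta'$ be unit vector fields in the directions of $u^\nu,u^{\nu'}$. Then $f\zeta$ and $f'\zeta'$ are unit vectors in $L^2(X;\mathcal K_{\mathbb C})$, and
$$\big|\langle\kappa(T)f,f'\rangle-\langle\Lambda(T)(f\zeta),f'\zeta'\rangle\big|\le\sum_g\|a_g\|_\infty\int|f(g^{-1}x)f'(x)|\,\psi_g(x)\,d\mu(x),$$
where $\psi_g(x)=\frac12\|\lambda(g)\zeta(g^{-1}x)-\zeta'(x)\|^2\le2$.

Let $A'=A\cap\{\|u^{\nu'}\|^2\le L/2\}$. Lemma 2(a) gives $\nu'(A')\le e^{-L/4}$. By Cauchy–Schwarz, $A'$ contributes at most $2e^{-L/8}\le 8/L$ to each integral.

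At points of $A\setminus A'$ where the integrand is nonzero, (2) and (3) give
$$\psi_g\le\frac4L\,\|u^{g_*\nu}-u^{\nu'}\|^2.$$
By Lemma 2(b), these points contribute at most $32/L$. This proves part 1. ∎

### Part 2

We first treat sequences that do not concentrate on small sets. The weights in the next proof adapt a construction of Ozawa [O].

**Lemma 4.** *If $f_n\to0$ weakly in $L^2(X)$ and $(|f_n|^2)$ is uniformly integrable, then $\|\kappa(T)f_n\|\le\|\Lambda(T)\|\,\|f_n\|+o(1)$.*

*Proof.* Identify $X$ with $\{\pm1\}^J$, where $J=\Gamma\times\{1,2,\dots\}$. Let $\chi_Z$, for finite $Z\subset J$, be the Walsh basis. Fix a proper integer-valued length function $|\cdot|$ on Γ, and put $\ell(h,k)=|h|+k$ and $\ell(Z)=\sum_{j\in Z}\ell(j)$.

Define unit vectors $\omega_Z\in\ell^2(J)$ by
$$\omega_Z(j)=1_Z(j)\sqrt{\ell(j)/\ell(Z)},$$
with $\omega_\emptyset$ an arbitrary unit vector. Define an isometry $V:L^2(X)\to L^2(X;\ell^2J)$ by $V\chi_Z=\chi_Z\,\omega_Z$, and put
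$$\Delta_T=V\kappa(T)-\Lambda(T)V.$$
It suffices to show that $\|\Delta_Tf_n\|\to0$.

*Claim 1. If the coefficients of $T$ are Walsh polynomials, then $\Delta_T$ is compact.*

For each $R$, only finitely many $Z$ satisfy $\ell(Z)\le R|Z|$. Indeed, at least half of such a set lies in the finite set $\{\ell\le2R\}$. This bounds $|Z|$, and hence $\ell(Z)$. So $\ell(Z)/|Z|\to\infty$ as $Z$ leaves every finite collection.

Apply (3) in $\ell^1(J)$, together with $\|\sqrt m-\sqrt{m'}\|_2^2\le\|m-m'\|_1$. For fixed $g$ and $Z_0$, and for $Z\neq\emptyset,Z_0$, this gives
$$\|\lambda(g)\omega_Z-\omega_{gZ}\|^2\le\frac{2|g||Z|}{\ell(Z)}\to0,\qquad\|\omega_{Z_0\triangle Z}-\omega_Z\|^2\le\frac{2\ell(Z_0)}{\ell(Z)}\to0.$$
For $T=\chi_{Z_0}[g]$ we have
$$\Delta_T\chi_Z=\chi_{Z_0\triangle gZ}\,\big(\omega_{Z_0\triangle gZ}-\lambda(g)\omega_Z\big).$$
These vectors are orthogonal and their norms tend to 0. So $\Delta_T$ is compact, and Claim 1 follows by linearity.

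*Claim 2. $V$ is bounded from $L^4(X)$ to $L^4(X;\ell^2J)$.*

We use Lust-Piquard's inequality [LP]. There is an absolute constant $C_0$ such that every $f=\sum_{Z\ne\emptyset}c_Z\chi_Z$ on a finite cube satisfies
$$\Big\|\Big(\sum_j\Big|\sum_{Z\ni j}|Z|^{-1/2}c_Z\chi_Z\Big|^2\Big)^{1/2}\Big\|_4\le C_0\|f\|_4.$$
Given a mean-zero Walsh polynomial $f$ on $X$, replace each sign $x_j$ by a product of $\ell(j)$ new independent signs. The character $\chi_Z$ then has degree $\ell(Z)$, and the left side becomes exactly $\|Vf\|_4$. Claim 2 follows by adding constants and by density.

By Claim 2 and Hölder's inequality, there is an absolute constant $C_1$ such that
$$\|\Delta_Tf\|_2\le C_1\sum_g\|a_g\|_4\,\|f\|_4\quad\text{for all }T\text{ and }f\in L^4(X).$$
Let $T'$ have coefficients $a'_g$ obtained by conditioning the $a_g$ on finitely many signs. Then $\|\Delta_{T-T'}\|\le4|T|_1$, and $\Delta_{T'}f_n\to0$ by Claim 1. Splitting $f_n$ at height $R$, we get
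$$\limsup_n\|\Delta_Tf_n\|\le C_1R\sum_g\|a_g-a'_g\|_4+4|T|_1\sup_n\|f_n1_{\{|f_n|>R\}}\|_2.$$
Choose $R$ large, and then condition on enough signs. The right side becomes arbitrarily small. ∎

*Upper bound for the essential norm.* Let $f_n$ be unit vectors tending weakly to 0. We use the Kadec–Pełczyński splitting lemma [AK, §5.2]: after passing to a subsequence, there are sets $A_n$ with $\mu(A_n)\to0$ such that $|f_n|^21_{X\setminus A_n}$ is uniformly integrable.

Put $f'_n=f_n1_{X\setminus A_n}$ and $f''_n=f_n1_{A_n}$. Both tend weakly to 0. The functions $|\kappa(T)f'_n|^2$ are uniformly integrable, while $\kappa(T)f''_n$ is bounded in $L^2$ and supported on a set of measure $o(1)$. So $\langle\kappa(T)f'_n,\kappa(T)f''_n\rangle\to0$. Lemma 4 and part 1 now give
$$\|\kappa(T)f_n\|^2\le\|\Lambda(T)\|^2\big(\|f'_n\|^2+\|f''_n\|^2\big)+o(1)=\|\Lambda(T)\|^2+o(1).$$
Hence $\|\kappa(T)\|_{\rm ess}\le\|\Lambda(T)\|$.

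*Lower bound.* Let $r_n$ be the Rademacher functions on [0,1]. For $\varphi\in L^2(X;\ell^2\Gamma)$ with finitely many nonzero coordinates, put
$$(U_n\varphi)(x)=\sum_h\varphi(x)(h)\,r_n(x_h).$$
Direct substitution gives $\kappa(T)U_n\varphi=U_n\Lambda(T)\varphi$. The functions $r_n(x_h)$, and $r_n(x_h)r_n(x_{h'})$ for $h\ne h'$, tend to 0 weak-* in $L^\infty(X)$. So $U_n\varphi\to0$ weakly and $\|U_n\varphi\|\to\|\varphi\|$. Applying this also to $\Lambda(T)\varphi$ gives $\|\Lambda(T)\varphi\|\le\|\kappa(T)\|_{\rm ess}\|\varphi\|$.

The two norms are therefore equal. So $\Lambda(T)\mapsto\kappa(T)$ extends to an isometric unital *-homomorphism from the C\*-algebra generated by the operators Λ(T) into the Calkin algebra of $L^2(X)$. Such a map preserves spectra. ∎

## 6. Proofs of the corollaries

*Proof of Corollary D.* Let $A\subset Y_r$ be $\mathcal R_p$-invariant with $\mu(A)>0$. By symmetry of $p$, the measure $\mu_A=\mu(\cdot\mid A)$ is stationary. Put
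$$T_A=\sum_{g\in F}1_A\,p_\bullet(g)\,[g^{-1}].$$
The direct integral description of Λ gives $\rho(p,\mu_A)\le\|\Lambda(T_A)\|\le r$. Since $\mathrm I(x;\gamma)\le\log|F|$, Theorem B gives
$$\log\frac1{\mu(A)}=D(\mu_A\|\mu)\le\frac{1+r}{1-r}\log|F|.$$
So every non-null invariant subset of $Y_r$ has measure at least $1/N$. This proves the first assertion.

The Markov operator on $L^2(Y_r)$ is the restriction of the self-adjoint operator $\kappa(T_{Y_r})$. Its essential norm is at most $r$ by Theorem C. On each ergodic component the eigenvalue 1 is therefore isolated, and it is simple by ergodicity. ∎

**Remark.** The number of components can grow linearly in $|F|$ with $r$ fixed. So the exponent in Corollary D, which tends to 1 as $r\to0$, cannot be taken below 1.

To see this, let $\Gamma=G\times\Gamma_0$, where $G$ is finite and $\Gamma_0$ is nonamenable with a finite symmetric generating set $S$. Partition $X$ into the $|G|$ translates of a fundamental domain for $G$. From $x$, choose $s\in S$ uniformly and move by the unique element of $G\times\{s\}$ that keeps $x$ in its piece. This kernel is symmetric, and every class is a copy of the Cayley graph of $(\Gamma_0,S)$. There are at least $|G|=|F|/|S|$ components.

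*Proof of Corollary E.* We use a standard exhaustion argument; compare [Ka]. Call a nonempty finite subset $C$ of an orbit *removable from* a set $B$ if $C\subset B$ and
$$\#\{(x,s)\in C\times S:\ sx\in B\setminus C\}\le\varepsilon d\,|C|.$$
The finite subsets of orbits have a Borel colouring by countably many colours in which distinct intersecting sets receive different colours [KM, §7]. List the colours so that each appears infinitely often.

Put $B_0=A$. Obtain $B_{n+1}$ from $B_n$ by deleting all sets of the $n$-th listed colour that are removable from $B_n$. Let $B=\bigcap_nB_n$. No set is removable from $B$. Such a set would be removable from $B_n$ for all large $n$, and so would have been deleted.

Suppose $\mu(B)>0$. Define a symmetric kernel by $p_x(s)=1/d$ when $s\in S$ and $x,sx\in B$, with the remaining mass at $e$. Every finite subset $C$ of a class in $B$ satisfies $\sum_{x\in C,\,y\notin C}p(x,y)\ge\varepsilon|C|$. Cheeger's inequality gives $\rho_p\le r:=\sqrt{1-\varepsilon^2}$ on $B$. Since
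$$\frac{1+r}{1-r}=\frac{(1+r)^2}{\varepsilon^2}\le\frac4{\varepsilon^2},$$
Corollary D gives $\mu(B)\ge(d+1)^{-4/\varepsilon^2}>\mu(A)$. This contradicts $B\subset A$.

So the deleted sets partition $A$ up to a null set. Let $\mathcal E$ be the resulting relation. Consider the pairs $(x,sx)$ joining two different classes, where the class of $x$ was deleted no later than that of $sx$. By removability and the mass transport principle, these pairs have total measure at most $\varepsilon d\,\mu(A)$. Every pair joining two classes is of this type or is the reverse of one, which gives the stated bound.

Finally, the vertex set of a factor-of-iid percolation of density δ corresponds to a set $A$ of measure δ. If $\delta<(d+1)^{-4/\varepsilon^2}$, then deleting on average at most $2\varepsilon d$ edges at each of its vertices leaves only finite clusters. This is (SiT). ∎
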